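\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Rm}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\aver}[1]{\langle #1\rangle}
\newcommand{\sE}{\mathsf E}
\newcommand{\sm}{\mathsf m}
\newcommand{\mG}{\mathcal G}
\newcommand{\mT}{\mathcal T}
\newcommand{\pin}{p^{\rm in}}
\newcommand{\dd}{\mathrm d}

\title{Validity of the paraxial approximation\\ for the Helmholtz equation in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a high frequency beam crossing a thick Gaussian random medium, modeled by the full Helmholtz equation at a fixed frequency and without absorption. With high probability, the backscattered field is smaller than any power of the wavelength, provided the thickness stays below the transport mean free path by a small power of the wavelength. We bound the error of the paraxial approximation from above and from below, with matching exponents. The It\^o-Schr\"odinger limit and the Gaussian speckle statistics of \cite{BN2} then follow for the Helmholtz field itself. The proof combines an approximately closed second moment equation for a one-way model of arbitrary order with a Wegner-type estimate that excludes strong resonances.
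\end{abstract}

\section{Introduction}\label{sec:intro}

Most of the theory of wave beams in turbulent media starts by replacing the Helmholtz equation with the paraxial equation. A boundary value problem thus becomes an evolution in depth. The physical literature holds, on the basis of perturbative arguments, that this step remains legitimate after many scattering events, as long as the scattering angles are small \cite{RKT}.

Much is known once the paraxial equation is accepted. Its white noise limit, the It\^o-Schr\"odinger equation, has closed equations for all moments \cite{DP,FS}. These were analyzed at fourth order in \cite{GS2}, and at all orders by Bal and Nair \cite{BN1}, who obtained complex Gaussian statistics in the scintillation regime. In \cite{BN2}, the same authors reached this conclusion from the paraxial equation, by showing that its moments nearly solve the closed equations. An extension to mixing media is announced in \cite{Waves}.

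The passage from the Helmholtz equation is less well understood. Layered media were treated in \cite{BCF,MM}. Garnier and S{\o}lna \cite{GS1} derived coupled It\^o-Schr\"odinger equations for the transmission and reflection operators of a three-dimensional slab. Gomez and Pinaud \cite{GP} obtained a fractional It\^o-Schr\"odinger equation for long-range correlations, in the presence of a small artificial absorption. These are limit theorems for particular scalings. To our knowledge, no previous result compares the lossless Helmholtz and paraxial fields in one realization of an isotropic medium, or determines the distance up to which they agree. The justification of the paraxial model is described as difficult in \cite{BN2} and is not attempted there.

\medskip

The aim of this paper is to answer these questions. We take the correlation length as the unit of length and study
\begin{equation}\label{eq:Helm}
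 (\partial_z^2+\Delta_x+k^2+V)p=0,\qquad (z,x)\in\Rm\times\Rm^d,\quad d\in\{1,2\}.
\end{equation}
Here $k\gg1$, and $V=k^2\sigma\nu$ inside a wide sample of thickness $L$, with $\nu$ a Gaussian field of order one. The scattering mean free path is of order $(k\sigma)^{-2}$. The transport mean free path, over which rays turn by an angle of order one \cite{KP}, is of order $\sigma^{-2}$. We set
\begin{equation}\label{eq:par}
 \vartheta^2=k^{-2}+\sigma^2L,\qquad \mu=\sigma+\vartheta^2,\qquad
 \sE=kL\mu^2\asymp \frac L{k^3}+k\sigma^2L+k\sigma^4L^3,
\end{equation}
so that $\vartheta$ bounds the typical angular width of the beam. Up to arbitrarily small powers of $k$, we show that backscattering is negligible when $L\ll\sigma^{-2}$, and that the paraxial approximation accumulates an error of size $\sE$.

There are two obstacles. The first is to show that the beam keeps a narrow angular spectrum over a large number of scattering lengths. For this we use the main idea of \cite{BN2}: iterate the Duhamel formula twice, and use the decorrelation in depth to close a moment equation approximately. In \cite{BN2} the remainder is estimated by summing a series, at a cost exponential in the optical depth $k^2\sigma^2L$. We estimate it by commutators and unitarity, with a time lag as in classical diffusion approximations \cite{KP}, and this allows optical depths close to $k^2$. We also borrow from \cite{BN2} the total variation norm in the Fourier domain. It gives uniform bounds, and it tolerates the singularity of the Green's function at grazing angles.

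The second obstacle is stability. Multiplier estimates such as those of \cite{PS} require a nontrapping medium, which they guarantee only for samples of diameter $\ll\sigma^{-1}$. We do not try to exclude trapping. We prove a crude polynomial bound on the resolvent, with high probability, and compensate with an approximate solution that is accurate to any order. The bound is obtained by spectral averaging in the spirit of \cite{Weg,FHLM,AENSS}, and is an analogue at fixed frequency of the bounds for most frequencies in \cite{LSW}. The approximate solution is a version of the classical one-way factorization \cite{Tay,FM}.

\medskip

Section \ref{sec:description} describes the medium and the wavefields. The results are stated in Section \ref{sec:main} and proved in Section \ref{sec:proofs}.

\section{Description of the random medium and the wavefields}\label{sec:description}

We write $\hat f(\xi)=\int e^{-i\xi\cdot x}f(x)\dd x$, $D=-i\nabla_x$, $\Delta=\Delta_x$ and $\aver\xi=(1+|\xi|^2)^{1/2}$. Unless otherwise indicated, $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and inner product of $L^2(\Rm^d)$, the latter antilinear in its first argument. We fix a smooth radial cutoff $0\le\varphi\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$.

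\paragraph{Gaussian random medium}
Let $\zeta$ be white noise on $\Rm^{1+d}$ and $\nu=\phi*\zeta$, where $\phi$ is a real Schwartz function with $\int\phi\ne0$. The medium is isotropic when $\phi$ is radial. Let $\mathfrak C$ be the covariance of $\nu$ and $R(x)=\int_\Rm\mathfrak C(z,x)\dd z$. Since $\hat R$ is nonnegative and $\hat R(0)>0$, the Hessian of $R$ at the origin is negative definite. We take
\[
 V(z,x)=k^2\sigma\,\chi(z)\chi_\perp(x)\,\nu(z,x),\qquad\sigma\ge0.
\]
The cutoffs are smooth with values in $[0,1]$, and their derivatives are bounded independently of all parameters. The function $\chi$ is supported in $(0,L)$ and equals $1$ on $[1,L-1]$. The function $\chi_\perp$ equals $1$ for $|x|\le\rho$ and vanishes for $|x|\ge\rho+1$. Thus $V$ is supported in $\Omega=[0,L]\times\{|x|\le\rho+1\}$.

\paragraph{Incident beam and Helmholtz field}
Let $u_0(x)=U(x/w)$ for a fixed Schwartz function $U\ne0$. Put $\kappa(\xi)=\sqrt{k^2-|\xi|^2}$, with $\kappa\in i\Rm_+$ when $|\xi|>k$. The incident beam is the solution of the free equation given by
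\[
 \widehat{\pin}(z,\xi)=e^{iz\kappa(\xi)}\varphi(4\xi/k)\hat u_0(\xi).
\]
The field $p$ is the solution of \eqref{eq:Helm} for which $p-\pin$ satisfies the Sommerfeld radiation condition. It exists and is unique for every realization \cite{CK}, and it solves
\begin{equation}\label{eq:LS}
 p=\pin+G(Vp),\qquad \widehat{Gf}(z,\xi)=\frac i{2\kappa}\int e^{i\kappa|z-s|}\hat f(s,\xi)\,\dd s,
\end{equation}
where $G$ is the outgoing resolvent of the free equation.

\paragraph{Paraxial field}
We compare $e^{-ikz}p$ with the solution of
\begin{equation}\label{eq:parax}
 \partial_zu=iH_{\rm p}(z)u,\qquad H_{\rm p}=\frac1{2k}\Delta+\frac{k\sigma}2\chi\nu,\qquad u(0)=u_0.
\end{equation}
Almost surely, each derivative of $\nu$ grows at most linearly in $x$. Hence \eqref{eq:parax} is well posed in the Schwartz class and preserves the $L^2$ norm.

\paragraph{Assumptions on the scales}
We fix $\gamma\in(0,1)$, as small as we wish, and assume throughout that
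\begin{equation}\label{eq:hyp}
 L\ge2,\qquad w\ge1,\qquad k^\gamma(L+w)\le\rho\le k^{1/\gamma},\qquad \sigma^2L\le k^{-\gamma}.
\end{equation}
Constants, and the meaning of ``$k$ large'', never depend on $(\sigma,L,w,\rho)$.

\section{Main results}\label{sec:main}

The first result holds whether or not the paraxial approximation is accurate.

\begin{theorem}[Absence of backscattering]\label{thm:back}
For every $N$ and all large $k$,
\[
 \Pm\Big(\sup_{z\le0,\ x\in\Rm^d}|p(z,x)-\pin(z,x)|>k^{-N}\Big)\le k^{-N}.
\]
\end{theorem}

Recall that $\mu$ and $\sE$ are defined in \eqref{eq:par}.

\begin{theorem}[Paraxial approximation]\label{thm:upper}
Let $\delta>0$ and $N\ge4$. For all large $k$ there is an event $\mG$ of probability at least $1-k^{-N}$ such that $e=1_\mG(e^{-ikz}p-u)$ satisfies, for all $z\in[0,L]$,
\[
 \sup_{x\in\Rm^d}\E|e(z,x)|^2+w^{-d}\,\E\int_{|x|\le\rho}|e(z,x)|^2\dd x\le k^\delta(\mu+\sE)^2 .
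\]
If $\chi$ is replaced by $1$ in \eqref{eq:parax}, the same holds with $\mu+\sE+k\sigma$ in place of $\mu+\sE$.
\end{theorem}

The rate $\sE$ is attained.

\begin{theorem}[Matching lower bound]\label{thm:lower}
Assume in addition that $w=1$, $L\ge k^\gamma$ and $k^\gamma\mu\le\sE\le k^{-\gamma}$. There is $c>0$ such that, for all large $k$,
\[
 \E\|e(L,\cdot)\|_{L^2(|x|\le\rho)}\ge c\,\sE .
\]
\end{theorem}

At the level of exponents, the error therefore reaches order one when
\[
 L\approx\min\big(k^3,\ k^{-1}\sigma^{-2},\ k^{-1/3}\sigma^{-4/3}\big).
\]

We turn to the statistical consequences. Let $\mathsf B$ be the Brownian field with covariance $\min(Z,Z')R(x-x')$, and let $\mathsf u$ solve the It\^o-Schr\"odinger equation
\begin{equation}\label{eq:ISE}
 \dd\mathsf u=\frac i2\Delta\mathsf u\,\dd Z-\frac{R(0)}8\mathsf u\,\dd Z+\frac i2\mathsf u\,\dd\mathsf B,\qquad\mathsf u(0)=U.
\end{equation}

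\begin{theorem}[White noise limit]\label{thm:ISE}
Let $w=1$, $\sigma=k^{-3/2}$ and $L=Zk$, with $Z>0$ fixed. As $k\to\infty$, the field $1_{|x|\le\rho}\,e^{-ikL}p(L,x)$ converges in law to $\mathsf u(Z,\cdot)$ in the norm topology of $L^2(\Rm^d)$.
\end{theorem}

In this scaling $\sE\asymp k^{-1}$, so the Helmholtz and paraxial fields differ by $k^{-1+o(1)}$.

The scintillation regime of \cite{BN2} corresponds to
\begin{equation}\label{eq:BN}
 k=\frac1{2\theta},\qquad L=\frac{\eta Z}{\eps\theta},\qquad\sigma=4\frac{\eps^{1/2}\theta^{3/2}}{\eta^{3/2}},\qquad w=\eps^{-\beta},
\end{equation}
where $\beta\ge1$ and $\eps=\eps(\theta)\to0$ as $\theta\to0$. One takes $\eta=1$ in the kinetic regime and $\eta=(\log|\log\eps|)^{-1}$ in the diffusive regime. Suppose that $\theta$ is bounded by a positive power of $\eps$, and let $u$ solve \eqref{eq:parax} with $\chi=1$. Theorems 3.1 and 3.2 of \cite{BN2} state that, for fixed $r,x_1,\dots,x_J$, the vector $\big(u(L,\eps^{-\beta}r+\eta x_j)\big)_{j\le J}$ converges in law to a complex Gaussian vector $\Phi$ with an explicit covariance. The vector $\Phi-\E\Phi$ is circular. The entries of $\E\Phi$ equal $e^{-R(0)Z/2}U(r)$ in the kinetic regime and vanish in the diffusive regime.

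\begin{corollary}[Speckle without absorption]\label{cor:speckle}
In the scaling \eqref{eq:BN}, assume that $\eps\ge\theta^{2-\gamma}$. Then $\big(e^{-ikL}p(L,\eps^{-\beta}r+\eta x_j)\big)_{j\le J}$ converges in law to $\Phi$. In particular, the limiting intensity is exponentially distributed in the diffusive regime.
\end{corollary}

\paragraph{Scaling in applications}
Take a correlation length of $2$\,mm, a wave number of $10^7\,\mathrm m^{-1}$ and $\sigma=5\times10^{-7}$, as in \cite{BN2}. Then $k=2\times10^4$. A path of $1$\,km has optical depth $50$ and $\sE\approx4\times10^{-3}$. A path of $10$\,km has $\sE\approx0.3$, while $\sigma^2L$ is still near $10^{-6}$. Our constants are not explicit, so these figures are only indicative. They suggest that the phase of the paraxial field becomes inaccurate long before any energy is reflected.

\section{Proofs of the main results}\label{sec:proofs}

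We construct a one-way wave $p_1$, show that it agrees with $p$ to any order, and then compare it with $u$.

Fix $N$ and $\delta\in(0,\gamma/100]$. We choose a large integer $n$, then a small $\tau>0$, and finally take $k$ large. We use the following conventions.
\begin{itemize}
\item $X\prec Y$, or $X=O_\prec(Y)$, means $|X|\le Ck^{C\tau}Y$ with deterministic constants. The constant in the exponent may depend on $n$ but not on $\tau$, so the factor $k^{C\tau}$ is absorbed by any fixed negative power of $k$.
\item $k^{O(1)}$ denotes a power of $k$ that is independent of $n$ and $\tau$.
\item $X$ is \emph{negligible} if $\E|X|^2\le Ck^{-N_n}$ uniformly in the depth $z\in[0,L]$, where $N_n\to\infty$ as $n\to\infty$. This property is preserved under multiplication by $k^{O(1)}$ and integration over $[0,L]$.
\end{itemize}

\subsection{One-way wave field and preparatory calculations}

\paragraph{A bounded medium with finite range}
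Let $\nu_1=(\phi\,\varphi(\cdot/k^\tau))*\zeta$. Choose $c_m>0$ decreasing so fast that $\sum_mc_m\|\nu_1\|_{C^m(B(y,1))}$ has Gaussian tails, uniformly in $k$. Let $\mathcal Y$ be the set of $y\in\Rm^{1+d}$ where this sum is at most $k^\tau$. Define $\tilde\nu=\nu_1\cdot(\varphi_0*1_{\mathcal Y})$, where $\varphi_0$ is a smooth probability density supported in the unit ball.

The field $\tilde\nu$ is stationary, and it is centered because it is odd in $\zeta$. For all $\alpha$ and $M$,
\begin{equation}\label{eq:trunc}
 \|\partial^\alpha\tilde\nu\|_\infty\le C_\alpha k^\tau,\qquad \E\sup_{B(y,1)}|\partial^\alpha(\nu-\tilde\nu)|^2\le C_{\alpha,M}k^{-M}.
\end{equation}
With $\lambda=8k^\tau$, the values of $\tilde\nu$ and its derivatives at depths $\le z-\lambda$ are independent of those at depths $\ge z$.

\paragraph{Symbols}
Set
\[
 K=k^{1+\delta}\vartheta,\qquad K_1=k^\delta K,\qquad P=\varphi(D/K_1),\qquad \mu_1=k^{4\delta}\mu,\qquad\varpi=k^{-\gamma/4}.
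\]
By \eqref{eq:hyp}, for large $k$,
\begin{equation}\label{eq:sizes}
 K\ge k^\delta,\qquad \frac{k\sigma}K\le\frac{k^{-\delta}}{\sqrt L},\qquad \frac{K_1^2}{k^2}\le\mu_1\le\varpi,\qquad \frac{K_1^2}k\le K\varpi .
\end{equation}
For $m=c\aver{\xi/K}^s$, with $c$ allowed to depend on $k$, we write $T\in\Psi(m)$ when the Weyl symbol $t$ of $T$ satisfies $|\partial_x^\alpha\partial_\xi^\beta t|\prec mK^{-|\beta|}$ for all $\alpha,\beta$. This is the semiclassical calculus with parameter $1/K$. By \cite[Theorems 4.18 and 4.23]{Zw},
\begin{equation}\label{eq:calc}
 \Psi(m)\Psi(m')\subset\Psi(mm'),\qquad[\Psi(m),\Psi(m')]\subset\Psi(mm'/K),\qquad \|T\|\prec1\ \text{ for }T\in\Psi(1).
\end{equation}

Define the self-adjoint operator
\[
 A(z)=A_0+A_1(z),\qquad A_0=k^{-2}\Delta P,\qquad A_1(z)=\sigma\chi(z)\tilde\nu(z,\cdot),
\]
and let $A^{(j)}=k^{-j}\partial_z^jA$. Then $A\in\Psi(\mu_1)$, and $A^{(j)}\in\Psi(\sigma k^{-j})$ for $j\ge1$.

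\begin{lemma}\label{lem:oneway}
There are noncommutative polynomials $B,H,\Lambda$ in the $A^{(j)}$, $j\ge0$, with the following properties.
\begin{enumerate}
\item[(i)] $H$ is self-adjoint, $B-1\in\Psi(\mu_1)$ and $H-\frac12A\in\Psi(\mu_1^2)$. Modulo $\Psi(\mu_1^2\varpi)$, the operator $H-\frac12A+\frac18A^2$ is a linear combination of the $A^{(j)}$ with $j\ge2$.
\item[(ii)] $kH=h(D)+Q(z)$, where $h(D)\in\Psi(K\varpi)$ is deterministic, $Q\in\Psi(k\sigma)$ vanishes for $z\notin(0,L)$, and $Q-\frac k2A_1\in\Psi(k\sigma\varpi)$.
\item[(iii)] If $\partial_za=ik(1+H)a$, then $p_1=Ba$ satisfies
\[
 \partial_zp_1=ik\Lambda p_1+\mathcal R_1a,\qquad \partial_z^2p_1+k^2(1+A)p_1=\mathcal R_2a,\qquad \mathcal R_1,\mathcal R_2\in\Psi(k^2\varpi^n).
\]
At $z=0$ and $z=L$, the operators $\Lambda$ and $B$ are the Taylor polynomials of degree $n$ of $(1+A_0)^{1/2}$ and $(1+A_0)^{-1/4}$.
\end{enumerate}
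\end{lemma}

\begin{proof}
We first work with formal series in noncommuting self-adjoint variables $A^{(j)}$ of degree $j+1$, with the derivation $\partial A^{(j)}=A^{(j+1)}$. The Riccati equation
\[
 \Lambda^2-i\partial\Lambda=1+A
\]
is solved degree by degree, and $\Lambda=1+\frac12A-\frac18A^2+\frac i4A^{(1)}+\cdots$. Put $\Gamma=\frac12(\Lambda+\Lambda^*)$. Then
\[
 \partial\Gamma=\tfrac i2(\Lambda^{*2}-\Lambda^2)=i(\Lambda^*\Gamma-\Gamma\Lambda).
\]
Define
\[
 B=\Gamma^{-1/2}=1-\tfrac14A+\cdots,\qquad 1+H=B^{-1}\Lambda B+iB^{-1}\partial B .
\]
Differentiating $B\Gamma B=1$ gives
\[
 B^{-1}\partial B+(\partial B)B^{-1}=i(B^{-1}\Lambda B-B\Lambda^*B^{-1}),
\]
which is the identity $H=H^*$. The two terms in $A^{(1)}$ cancel in $H$, so that $H=\frac12A-\frac18A^2$ up to degree two. The definition of $H$ reads $\partial B+iB(1+H)=i\Lambda B$. Together with the Riccati equation, it gives the equations in (iii) with zero remainders.

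We now truncate $\Lambda,B,H$ at degree $n$ and substitute the operators, with $\partial=k^{-1}\partial_z$. The truncation of $H$ is still self-adjoint. A monomial of degree $l$ belongs to $\Psi(\varpi^l)$, which proves (iii).

A monomial of $H-\frac12A$ either has at least two factors, or is some $A^{(j)}$ with $j\ge2$. In the second case it belongs to $\Psi(\sigma k^{-2})\subset\Psi(\mu_1^2)$. A monomial with at least two factors, other than $A^2$, contains a third factor or a derivative, and so gains $\varpi$. This proves (i).

For (ii), let $h(D)$ be the value of $kH$ when $A_1$ is replaced by $0$, and use \eqref{eq:sizes}. Each term of $Q$ contains $A_1$ or one of its derivatives. Each term other than $\frac k2A_1$ gains a further factor $\varpi$.
\end{proof}

From now on $a$ is the solution, for $z\in\Rm$, of
\begin{equation}\label{eq:a}
 \partial_za=i(k+h(D)+Q(z))a,\qquad \hat a(0,\xi)=\varphi(4\xi/k)(1-|\xi|^2/k^2)^{1/4}\hat u_0(\xi),
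\end{equation}
and $p_1=Ba$. This evolution is unitary and preserves the Schwartz class. The state $a(z)$ depends on the medium only at depths $\le z$, and it is deterministic for $z\le0$. We write $\sm_z(T)=(a(z),Ta(z))$, so that
\begin{equation}\label{eq:Heis}
 \partial_z\sm_z(T)=\sm_z\big(i[T,h(D)+Q(z)]\big).
\end{equation}

\begin{lemma}\label{lem:moments}
For $z\in[0,L]$,
\begin{equation}\label{eq:conf}
 \E\|\aver{D/K}^na(z)\|^2\le Cw^d .
\end{equation}
For every realization and each integer $m\ge0$,
\begin{equation}\label{eq:det}
 \|\aver x^ma(z)\|\prec w^{d/2}(w+L)^m,\qquad\|\aver D^ma(z)\|\prec w^{d/2}(1+k\sigma L)^m .
\end{equation}
Consequently, for $T\in\Psi(1)$ the following are negligible:
\begin{equation}\label{eq:negl}
 \|\aver D^2(1-P)Ta\|,\qquad\|1_{|x|\ge\rho}Ta\|,\qquad\|(\nu-\tilde\nu)Ta\| .
\end{equation}
\end{lemma}

\begin{proof}
Each iterated commutator of $h(D)+Q$ with the coordinates $x_j$ differentiates its symbol in $\xi$, and belongs to $\Psi(1)$ by \eqref{eq:sizes}. Hence $\partial_z\|x^\alpha a\|\prec\sum_{\alpha'<\alpha}\|x^{\alpha'}a\|$, and the first bound in \eqref{eq:det} follows by induction. The second is obtained in the same way, since commutators with the $D_j$ belong to $\Psi(k\sigma)$.

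We now derive the approximately closed moment equation. Let $F\in\Psi(f)$ be a deterministic Fourier multiplier. By \eqref{eq:Heis},
\[
 \partial_z\sm_z(F)=\sm_z(T),\qquad T=i[F,Q(z)]\in\Psi(fk\sigma/K).
\]
By stationarity, $\E Q(z)$ commutes with lateral translations. It is therefore a Fourier multiplier, and $\E T=0$.

We transport $T$ along the free evolution over a distance $s\le\lambda$. Put
\[
 \mathcal DT=i[T,h(D)],\qquad T_s=\sum_{l=0}^n\frac{s^l}{l!}\mathcal D^lT .
\]
Each application of $\mathcal D$ gains a factor $\varpi$. In particular
\begin{equation}\label{eq:Ts}
 T_s-T\in\Psi(f\varpi k\sigma/K).
\end{equation}
We have $\partial_sT_s=\mathcal DT_s-\frac{s^n}{n!}\mathcal D^{n+1}T$. Differentiating $\sm_{z-s}(T_s)$ in $s$ gives
\[
 \sm_z(T)=\sm_{z-\lambda}(T_\lambda)+\int_0^\lambda\sm_{z-s}\Big(i[T_s,Q(z-s)]+\frac{s^n}{n!}\mathcal D^{n+1}T\Big)\dd s .
\]
The operator $T_\lambda$ is centered and independent of $a(z-\lambda)$, so the first term has mean zero. We obtain
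\begin{equation}\label{eq:closed}
 \partial_z\E\sm_z(F)=\int_0^\lambda\E\sm_{z-s}\Big(i[T_s,Q(z-s)]+\frac{s^n}{n!}\mathcal D^{n+1}T\Big)\dd s .
\end{equation}

Take $F=\aver{D/K}^{2n}$ and let $M=\sup_{z\le L}\E\sm_z(F)$, which is finite by \eqref{eq:det}. By \eqref{eq:calc}, the right-hand side of \eqref{eq:closed} is $O_\prec\big(((k\sigma/K)^2+\varpi^{n+1})M\big)$. For large $n$, \eqref{eq:sizes} then gives
\[
 M\le\sm_0(F)+O_\prec(k^{-2\delta}M).
\]
Thus $M\le2\sm_0(F)\le Cw^d$, which is \eqref{eq:conf}.

The first quantity in \eqref{eq:negl} is $O_\prec\big(K^2k^{-\delta(n-2)}\|\aver{D/K}^na\|\big)$. The bounds \eqref{eq:det} also hold for $Ta$. With $m=n$, they show that the second quantity is $O_\prec(w^{d/2}k^{-\gamma n})$. The third is at most $\|\aver x^{-d}(\nu-\tilde\nu)\|_\infty\|\aver x^dTa\|$, and we sum \eqref{eq:trunc} over unit cells.
\end{proof}

\subsection{Convergence of wavefields: from Helmholtz to paraxial}

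Theorems \ref{thm:back} and \ref{thm:upper} rest on the following comparison.

\begin{theorem}\label{thm:decomp}
There is an event $\mG$ of probability at least $1-\frac12k^{-N}$ such that
\[
 1_\mG\sup_x|p(z,x)-p_1(z,x)|\quad(0\le z\le L)\qquad\text{and}\qquad1_\mG\sup_{z\le0,\,x}|p(z,x)-\pin(z,x)|
\]
are negligible.
\end{theorem}

\begin{proof}
Let $p_2=\pin+G(Vp_1)$. This function is defined on $\Rm^{1+d}$, since $V$ is supported in $\Omega$. By \eqref{eq:LS},
\[
 p-p_2=GV(p-p_1),\qquad (1-GV)(p-p_1)=p_2-p_1\quad\text{on }\Omega .
\]
Let $\mG_0=\{\|\nu\|_{C^n(\Omega)}\le k\}$, whose complement has probability smaller than any power of $k$. Let $\mG$ be its intersection with the event of Lemma \ref{lem:stab} below. On $\mG$ we have
\[
 \sup|p-p_2|\le k^{C_N}\|p_2-p_1\|_{L^2(\Omega)},
\]
with $C_N$ independent of $n$. By Lemma \ref{lem:cons} below, $1_{\mG_0}\|\hat p_2(z)-\hat p_1(z)\|_{L^1}$ is negligible, and it controls $\sup_x|p_2-p_1|$. This proves the first claim.

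For $z\le0$, formula \eqref{eq:LS} shows that $\hat p_2-\widehat{\pin}$ equals $e^{i\kappa|z|}$ times its value at $z=0$. That value is negligible in $L^1$ on $\mG_0$, again by Lemma \ref{lem:cons}. Since $|e^{i\kappa|z|}|\le1$, the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:back} and \ref{thm:upper}]
Theorem \ref{thm:back} follows from Theorem \ref{thm:decomp} and Markov's inequality. Since $\delta$ can be taken arbitrarily small, it suffices to prove Theorem \ref{thm:upper} with $k^{17\delta}$ in place of $k^\delta$.

Let $v=e^{-ikz}a$, so that $\partial_zv=ikHv$. We have
\begin{equation}\label{eq:diff}
 kH-H_{\rm p}=k\big(H-\tfrac12A\big)-\frac1{2k}\Delta(1-P)-\frac{k\sigma}2\chi(\nu-\tilde\nu).
\end{equation}
The last two terms applied to $v$ are negligible by \eqref{eq:negl}. The first has norm $O_\prec(k\mu_1^2)$. Also $\|v(0)-u_0\|\le Ck^{-2}w^{d/2}$. Since $H_{\rm p}$ is symmetric, $\partial_z\|v-u\|\le\|(kH-H_{\rm p})v\|$. Using $B-1\in\Psi(\mu_1)$ and $\mu\ge k^{-2}$, we get
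\begin{equation}\label{eq:L2}
 \E\|v(z)-u(z)\|^2+\E\|e^{-ikz}p_1(z)-u(z)\|^2\prec w^dk^{16\delta}(\mu+\sE)^2 .
\end{equation}
If $\chi$ is replaced by $1$ in \eqref{eq:parax}, there is one more term, $\frac{k\sigma}2(1-\chi)\nu v$. It is supported on a set of depths of length at most $2$, so it adds $k\sigma$ to $\mu+\sE$.

For the pointwise bound, fix $z$ and consider the random linear map $\mathcal E:u_0\mapsto e^{-ikz}p_1(z)-u(z)$. It does not involve $\chi_\perp$, so it commutes with joint lateral translations of the data and the medium. Write $f^y=f(\cdot-y)$ and $u_\alpha=(\partial^\alpha U)(\cdot/w)$. Sobolev's inequality at scale $w$, applied to $y\mapsto(\mathcal Eu_0^y)(x)$, gives
\[
 \E|(\mathcal Eu_0)(x)|^2\le Cw^{-d}\sum_{|\alpha|\le2}\int\E|(\mathcal Eu_\alpha^y)(x)|^2\dd y
 =Cw^{-d}\sum_{|\alpha|\le2}\E\|\mathcal Eu_\alpha\|^2 .
\]
We apply \eqref{eq:L2} to the profiles $\partial^\alpha U$. Finally, Theorem \ref{thm:decomp} allows us to replace $p_1$ by $p$ on $\mG$.
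\end{proof}

\paragraph{Control of the error terms}
It remains to prove the two lemmas used in Theorem \ref{thm:decomp}. The first shows that $p_1$ nearly solves \eqref{eq:LS}.

\begin{lemma}\label{lem:cons}
The quantities $\|\hat p_1(0)-\widehat{\pin}(0)\|_{L^1}$ and $1_{\mG_0}\|\hat p_2(z)-\hat p_1(z)\|_{L^1}$, $0\le z\le L$, are negligible.
\end{lemma}

\begin{proof}
For $|\xi|\le K_1$, the symbol of $1+A_0$ is $\kappa^2/k^2$. For $|\xi|\ge K_1$, the function $\hat u_0$ is negligible in every weighted norm. The first claim thus follows from Lemma \ref{lem:oneway}(iii) and the choice of $a(0)$.

The same lemma and \eqref{eq:negl} show that $(\partial_z-i\kappa)\hat p_1$ is negligible in $L^2(|\xi|\le k/2)$ at $z=0$ and at $z=L$. They also show that the residual
\[
 r=(\partial_z^2+\Delta+k^2+V)p_1=\mathcal R_2a+\Delta(1-P)p_1+k^2\sigma\chi\big[\chi_\perp(\nu-\tilde\nu)+(\chi_\perp-1)\tilde\nu\big]p_1
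\]
is negligible in $L^2$.

Consider first $|\xi|\le k/2$, where $\kappa\ge k/2$. The function $y=\hat p_1(\cdot,\xi)$ satisfies $-y''-\kappa^2y=\widehat{Vp_1}-\hat r$. Hence
\[
 y(z)=\frac i{2\kappa}\int_0^Le^{i\kappa|z-s|}(\widehat{Vp_1}-\hat r)(s)\,\dd s
 +\frac{e^{i\kappa z}}{2i\kappa}(y'+i\kappa y)(0)-\frac{e^{i\kappa(L-z)}}{2i\kappa}(y'-i\kappa y)(L).
\]
By the preceding estimates, the right-hand side equals $\hat p_2(z)$ up to a term that is negligible in $L^2(|\xi|\le k/2)$, and therefore in $L^1(|\xi|\le k/2)$.

For $|\xi|>k/2$ we have $\widehat{\pin}=0$, and $\hat p_1$ is negligible in $L^1$ by \eqref{eq:negl}. It remains to bound the integral of $|\kappa|^{-1}|\widehat{Vp_1}(s,\xi)|$ over this region. Let
\[
 g=1_{|\xi|>k/2}\aver\xi^2\widehat{Vp_1}(s,\xi).
\]
The function $|\kappa|^{-1}\aver\xi^{-2}$ has $L^{3/2}$ norm $k^{O(1)}$. The integral is thus at most $k^{O(1)}\|g\|_2^{2/3}\|g\|_\infty^{1/3}$. On $\mG_0$ we have $\|V\|_{C^n}\le Ck^3$. By \eqref{eq:det},
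\[
 \|g\|_\infty\le\|(1-\Delta)(Vp_1)\|_{L^1}\le k^{O(1)},\qquad
 \|g\|_2\prec k^{O(1)}(K/k)^{n}\|\aver{D/K}^na\| .
\]
Since $K/k\le\varpi$, we conclude with \eqref{eq:conf}.
\end{proof}

The second lemma is the stability estimate. It uses no information about the rays of the medium.

\begin{lemma}\label{lem:stab}
There is a constant $C_N$ such that, with probability at least $1-\frac14k^{-N}$, every $f\in L^2(\Omega)$ satisfies
\[
 \sup_{\Rm^{1+d}}|GVf|\le k^{C_N}\|(1-GV)f\|_{L^2(\Omega)} .
\]
\end{lemma}

\begin{proof}
Let $\Omega'$ be a neighborhood of $\Omega$ of large fixed thickness, so that $g=\phi*1_{\Omega'}/\int\phi$ takes values in $[\frac12,\frac32]$ on $\Omega$. Separating the component of $\zeta$ along $1_{\Omega'}$, we write $\nu=\nu_0+tg$. The Gaussian variable $t$ is independent of $\nu_0$, and its density is bounded by $k^{O(1)}$. On $\Omega$, put
\[
 \omega=(k^2\sigma\chi\chi_\perp g)^{1/2},\qquad b_t=\nu_0/g+t,\qquad\mT=\omega G\omega,
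\]
so that $V=\omega b_t\omega$.

In dimensions $2$ and $3$ the kernel of $G$ is locally square integrable. Both $\|G\|_{L^2(\Omega)\to L^\infty}$ and the Hilbert--Schmidt norm of the deterministic operator $\mT$ are therefore $k^{O(1)}$. Moreover $\mT=\mT_1+i\mT_2$ with $\mT_1,\mT_2$ self-adjoint and $\mT_2\ge0$, because $\operatorname{Im}G\ge0$. In this proof, norms and inner products are those of $L^2(\Omega)$.

Outside an event of probability smaller than any power of $k$, we have $\|\nu_0/g\|_\infty\le k$ and $|t|\le k$. Fix such a $\nu_0$, and let $M=2k$, so that $\|b_t\|_\infty\le M$. Given $s>0$, call $t\in[-k,k]$ \emph{bad} if some unit vector $\psi$ satisfies $\|\psi-\mT b_t\psi\|\le s$. We estimate the measure of the set of bad values.

Let $t$ be bad. Pairing with $b_t\psi$ and taking imaginary parts gives $(b_t\psi,\mT_2b_t\psi)\le Ms$. Since $\mT_2\ge0$, it follows that
\[
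 \|\psi-\mT_1b_t\psi\|\le s':=s+(\|\mT_2\|Ms)^{1/2}.
\]
We take $s$ so small that $s'\le\frac14$. If $t_1,t_2$ are bad, with vectors $\psi_1,\psi_2$, then $(b_{t_1}\psi_1,\psi_2)$ and $(\psi_1,b_{t_2}\psi_2)$ are both within $Ms'$ of $(b_{t_1}\psi_1,\mT_1b_{t_2}\psi_2)$. Therefore
\begin{equation}\label{eq:orth}
 |t_1-t_2|\,|(\psi_1,\psi_2)|\le2Ms' .
\end{equation}

Let $\Pi$ be the spectral projection of $\mT_1$ on the eigenvalues of modulus at least $1/(4M)$. Its rank is at most $16M^2\|\mT\|_{\rm HS}^2$. For a bad value we have $\|(1-\Pi)\psi\|\le s'+\frac14\le\frac12$, and so $\|\Pi\psi\|^2\ge\frac34$.

Put $J=3\operatorname{rank}\Pi+1\le k^{O(1)}$. Suppose there were $J$ bad values at mutual distances at least $2Ms'J$. By \eqref{eq:orth}, the Gram matrix of the corresponding vectors would have norm at most $2$. This would give
\[
 \tfrac34J\le\sum_j\|\Pi\psi_j\|^2\le2\operatorname{rank}\Pi,
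\]
a contradiction. The bad set is thus covered by $J$ intervals of length $4Ms'J$, and its probability is at most $k^{O(1)}s^{1/2}$. We choose for $s$ a negative power of $k$ that makes this smaller than $\frac18k^{-N}$.

If $t$ is not bad, then $\|\omega f\|\le s^{-1}\|(1-\mT b_t)\omega f\|=s^{-1}\|\omega(1-GV)f\|$. Since $GVf=G(\omega b_t\,\omega f)$, the lemma follows.
\end{proof}

\subsection{Proof of the lower bound}

The first neglected term, $-\frac18A^2$, has a sign. Its effects therefore add up along the path.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Since $w=1$, the constant $\|a\|$ and the initial value $\|\nabla a(0)\|$ are of order one. Since $L\ge k^\gamma$, we have $k\sigma/K\le\varpi$. For $T\in\Psi(1)$, \eqref{eq:Heis} then gives $\partial_z\sm_z(T)\prec\varpi$. If $T$ is determined by the medium at depths $\ge z$, we go back to depth $z-\lambda$, use independence, and return to depth $z$. This yields
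\begin{equation}\label{eq:dec}
 \E\sm_z(T)=\E\sm_z(\E T)+O_\prec(\varpi).
\end{equation}

We first show that the beam does spread. Apply \eqref{eq:closed} with $F=-\Delta$, and put $q=\frac k2A_1$. By \eqref{eq:Ts} and Lemma \ref{lem:oneway}(ii), modulo $\Psi(k^2\sigma^2\varpi\aver{\xi/K}^2)$,
\[
 i[T_s,Q(z-s)]=-[[-\Delta,q(z)],q(z-s)]=2\nabla q(z)\cdot\nabla q(z-s).
\]
We use \eqref{eq:conf} for the error and \eqref{eq:dec} for the main term. By \eqref{eq:trunc},
\[
 \int_0^\lambda\E[\nabla\tilde\nu(z,x)\cdot\nabla\tilde\nu(z-s,x)]\,\dd s=-\tfrac12\Delta R(0)+o(1).
\]
For $\lambda+1\le z\le L-1$ we obtain, up to a negligible term,
\[
 \partial_z\E\|\nabla a\|^2=k^2\sigma^2\big(-\tfrac14\Delta R(0)\|a\|^2+o(1)\big).
\]
At the remaining depths the derivative is $O_\prec(k^2\sigma^2)$, again up to a negligible term. Hence, for $L/2\le z\le L$,
\[
 \E\|\nabla a(z)\|^2\ge c(1+k^2\sigma^2L)=ck^2\vartheta^2 .
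\]
The inequality $\|\nabla a\|^2\le\|a\|\|\Delta a\|$ and \eqref{eq:negl} then give $\E\|A_0a(z)\|^2\ge c\vartheta^4$ on this interval.

The operators $A_1$ and $A^{(j)}$, $j\ge1$, are centered. By Lemma \ref{lem:oneway}(i) and \eqref{eq:dec},
\[
 \E\sm_z\big(H-\tfrac12A\big)=-\tfrac18\big(\E\|A_0a\|^2+\sigma^2\chi^2\,\E[\tilde\nu^2]\,\|a\|^2\big)+O_\prec(\mu_1^2\varpi).
\]
Since $\mu_1^2\varpi=k^{8\delta-\gamma/4}\mu^2$ and $8\delta<\gamma/4$, we conclude that
\begin{equation}\label{eq:sign}
 k\int_0^L\E\sm_z\big(H-\tfrac12A\big)\dd z\le-c\,\sE .
\end{equation}

Now $(u(0),v(0))$ is real, and $\partial_z(u,v)=i(u,(kH-H_{\rm p})v)$. We insert \eqref{eq:diff} and replace $u$ by $v$ in the first argument. By \eqref{eq:L2}, this replacement costs $O_\prec(k^{16\delta}\sE^2)=o(\sE)$ in expectation after integration in $z$. Thus \eqref{eq:sign} gives $\E\operatorname{Im}(u(L),v(L))\le-c\,\sE$.

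The region $|x|\ge\rho$ contributes negligibly by \eqref{eq:negl}, and
\[
 \Big|\operatorname{Im}\int_{|x|\le\rho}\bar uv\Big|=\Big|\operatorname{Im}\int_{|x|\le\rho}\bar u(v-u)\Big|\le\|u_0\|\,\|v-u\|_{L^2(|x|\le\rho)} .
\]
It follows that $\E\|v(L)-u(L)\|_{L^2(|x|\le\rho)}\ge c\,\sE$. The complement of $\mG$ contributes $O(k^{-4})=o(\sE)$. Finally $\|(B-1)v\|\prec k^{4\delta}\mu$, which is also $o(\sE)$. Theorem \ref{thm:decomp} completes the proof.
\end{proof}

\subsection{Proof of the statistical limits}

For the paraxial equation, the white noise limit is due to \cite{FS}. We include a short version of the moment argument of \cite{BN2}, adapted to $L^2$.

\begin{proof}[Proof of Theorem \ref{thm:ISE}]
Let $\tilde u$ solve \eqref{eq:parax} with $\tilde\nu$ in place of $\chi\nu$. Here $\mu$, $\sE$ and $k\sigma$ are $O(k^{-1/2})$. The proof of \eqref{eq:L2}, Theorem \ref{thm:decomp} and \eqref{eq:negl} show that $1_{|x|\le\rho}e^{-ikL}p(L)-\tilde u(L)\to0$ in $L^2$, in probability. It is thus enough to study $\tilde u$.

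Let $\psi$ be a tensor product of copies of $\tilde u$ and of its conjugate, in variables $x_j$. Put $s_j=1$ for the former and $s_j=-1$ for the latter, and define
\[
 \mathcal H=\frac12\sum_js_j\Delta_j,\qquad q(z)=\frac1{2\sqrt k}\sum_js_j\tilde\nu(z,x_j),\qquad\mathcal V=\frac18\sum_{j,l}s_js_lR(x_j-x_l).
\]
Then $\partial_z\psi=i(k^{-1}\mathcal H+q)\psi$. By \cite{DP}, equation \eqref{eq:ISE} has a unique solution, its $L^2$ norm is conserved, and its corresponding moment is $e^{Z(i\mathcal H-\mathcal V)}\psi(0)$.

For a Schwartz function $\Phi_0$, let $\Phi(z)=e^{(Z-z/k)(-i\mathcal H-\mathcal V)}\Phi_0$, which is bounded in $H^2$. We have
\begin{equation}\label{eq:dual}
 \partial_z(\Phi,\psi)=k^{-1}(\Phi,\mathcal V\psi)+(\Phi,iq\psi).
\end{equation}
The operator $q$ has norm $O_\prec(k^{-1/2})$ on $L^2$ and on $H^2$. For $z\ge2\lambda$, two applications of the equation for $\psi$ give, with $\Phi=\Phi(z)$,
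\[
 (\Phi,iq(z)\psi(z))=(\Phi,iq(z)\psi(z-\lambda))-\int_0^\lambda(\Phi,q(z)q(z-s)\psi(z-2\lambda))\,\dd s+O_\prec(k^{-3/2}).
\]
The first term has mean zero. In the second, $\psi(z-2\lambda)$ is independent of the two potentials. By \eqref{eq:trunc} and the evenness of $\mathfrak C$, the function $\int_0^\lambda\E[q(z)q(z-s)]\dd s$ equals $k^{-1}\mathcal V$ up to a negligible error, uniformly. Replacing $\psi(z-2\lambda)$ by $\psi(z)$ then costs $O_\prec(k^{-3/2})$.

The expectation of \eqref{eq:dual} is therefore $O_\prec(k^{-3/2})$ for $z\ge2\lambda$, and it is $O_\prec(k^{-1/2})$ for $z\le2\lambda$. Integrating over $[0,Zk]$, we find that $\E(\Phi_0,\psi(L))$ converges to $(\Phi_0,e^{Z(i\mathcal H-\mathcal V)}\psi(0))$.

The coordinates of $\tilde u(L)$ in the Hermite basis are bounded and their joint moments converge. They thus converge in law to the coordinates of $\mathsf u(Z)$. Since $\|\tilde u(L)\|=\|\mathsf u(Z)\|=\|U\|$, the expected squared norms of the tails of the two expansions converge as well. This gives convergence in law in $L^2$.
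\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:speckle}]
In the scaling \eqref{eq:BN},
\[
 \mu+\sE+k\sigma\le C\eta^{-3}\big(\theta^2/\eps+\theta^{1/2}\big).
\]
This is bounded by a positive power of $\theta$. By the last statement of Theorem \ref{thm:upper}, the Helmholtz and paraxial vectors differ by a quantity that tends to zero in probability. The paraxial vector converges in law to $\Phi$ by \cite{BN2}.
\end{proof}

\section{Conclusions}

We have compared the Helmholtz and paraxial fields in a single realization of a lossless random medium, at a fixed frequency. Reflection is negligible almost up to the transport mean free path, and the error of the paraxial model grows like $kL(\sigma+\vartheta^2)^2$. The white noise and speckle limits of the paraxial theory carry over to the Helmholtz field.

The proofs use the smoothness of the medium and of the faces of the sample, and the rapid decay of correlations. They do not cover Kolmogorov spectra without an inner scale, or samples of infinite width. We expect a reflection of order one when $\sigma^2L$ is of order one, but we have not proved it. When $\sE\gg1$, the one-way model \eqref{eq:a} remains accurate by Theorem \ref{thm:decomp}. Its statistics in that range are left open.

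\end{document}
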